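\documentclass[a4paper]{amsart}
\usepackage{amsmath,amssymb,amsthm,mathrsfs}
\usepackage[colorlinks=true,linkcolor=blue]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{claim}[theorem]{Claim}
\newtheorem{fact}[theorem]{Fact}
\newtheorem{question}[theorem]{Question}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{notation}[theorem]{Notation}

\newcommand{\MM}{\mathsf{MM}^{++}}
\newcommand{\MMM}{\mathsf{MM}^{+++}}
\newcommand{\LC}{\mathsf{LC}}
\newcommand{\Ord}{\mathsf{Ord}}
\newcommand{\uB}{\Gamma^\infty}
\newcommand{\C}{\mathcal{C}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\X}{\mathbb{X}}
\newcommand{\cX}{\mathcal{X}}
\newcommand{\cU}{\mathcal{U}}
\newcommand{\pw}{\mathscr{P}}
\newcommand{\Ult}{\mathrm{Ult}}
\newcommand{\ot}{\mathrm{ot}}
\newcommand{\rest}{\restriction}

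\begin{document}

\title[$\MM$ decides the $\omega_1$-Chang model]{Martin's Maximum$^{++}$ decides the theory of the $\omega_1$-Chang model}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Assuming a proper class of extendible cardinals, we prove that all set generic extensions satisfying $\MM$ have the same theory for $L(\Ord^{\omega_1},\uB)$,where $\uB$ is the collection of universally Baire sets. Thus
\begin{enumerate}
\item Viale's generic absoluteness theorem for the $\omega_1$-Chang model holds with $\MM$ in place of $\MMM$, and
\item when no parameters from $H(\omega_2)$ are used, it holds for all forcings, including those which collapse $\omega_1$.
\end{enumerate}
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

Given a cardinal $\nu$, the $\nu$-Chang model $L(\Ord^\nu)$ is the least inner model of $\mathsf{ZF}$ which contains every function from $\nu$ into the ordinals.
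Let $\uB$ be the collection of universally Baire sets of reals.
For $A\in\uB$ and a set generic extension $U$ of $V$, let $A^U$ be the reinterpretation of $A$ in $U$.

\begin{definition}
\leavevmode
\begin{enumerate}
\item $\C$ is the model $L(\Ord^{\omega_1},\uB)$, in a language with a constant for $\uB$.
\item $\LC$ is the statement that there is a proper class of supercompact cardinals which are limits of supercompact cardinals.
\end{enumerate}
\end{definition}

A proper class of extendible cardinals implies $\LC$, and $\LC$ is preserved by set forcing.
We show that under $\LC$ the forcing axiom $\MM$ of Foreman, Magidor and Shelah \cite{FMS} leaves no first order question about $\C$ open to forcing.

\begin{theorem}\label{main}
Assume $\LC$. Let $A\in\uB$ and let $\varphi$ be a formula.
\begin{enumerate}
\item If $U_0$ and $U_1$ are set generic extensions of $V$ which satisfy $\MM$, then
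\[\C^{U_0}\models\varphi[A^{U_0}]\quad\text{if and only if}\quad \C^{U_1}\models\varphi[A^{U_1}].\]
\item Suppose that $U$ is a stationary set preserving generic extension of $V$, and that $\MM$ holds in both $V$ and $U$. Then for all $x\in H(\omega_2)^V$,
\[\C^{V}\models\varphi[A,x]\quad\text{if and only if}\quad \C^{U}\models\varphi[A^{U},x].\]
\end{enumerate}
\end{theorem}

The model for this theorem is Woodin's result that, in the presence of large cardinals, set forcing cannot change the theory of $L(\Ord^\omega)$ (see \cite{La04}).
One cardinal higher this is false as stated, because the Continuum Hypothesis is a statement about $L(\Ord^{\omega_1})$.
Some axiom must therefore be held fixed, and the problem is to identify it.

There have been two partial solutions.
The first concerns the smaller model $L(\pw(\omega_1))$.
Asper\'o and Schindler \cite{AS} proved that $\MM$ implies Woodin's Axiom $(*)$.
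By Woodin's analysis of $\mathbb{P}_{\max}$ \cite{Wo10}, it follows that $\MM$ and a proper class of Woodin cardinals fix the theory of $L(\pw(\omega_1))$.
The second reaches the whole $\omega_1$-Chang model, at the cost of a new axiom.

\begin{theorem}[Viale \cite{Vi16b}]\label{viale}
Assume $\MMM$ and suitable large cardinals.
Then no stationary set preserving forcing which preserves $\MMM$ changes the theory of $L(\Ord^{\omega_1})$ with parameters in $\pw(\omega_1)$.
\end{theorem}

The axiom $\MMM$ strengthens $\MM$ by requiring that every stationary set preserving poset be absorbed by a presaturated tower with a strong rigidity property.
Its consistency was established from hypotheses in the region of huge cardinals.
Clause (2) of Theorem \ref{main} shows that the strengthening is not needed.
Clause (1) compares models which need not agree about $\omega_1$, and to our knowledge it is new even for $\MMM$.

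Blue, Larson and Sargsyan \cite{BLS} come to the same problem from determinacy.
They prove that the $\mathbb{P}_{\max}$ extension of a minimal Nairian model is closed under $\omega_1$-sequences in the $\mathbb{P}_{\max}$ extension of the ambient model.
They then ask whether absoluteness for Woodin's model $\mathrm{CM}^+$, the Chang model with the club filters added, yields absoluteness for $L(\Ord^{\omega_1})$ under stationary set preserving forcing.
They also ask whether $(*)$ has analogues for larger cardinals.
Theorem \ref{main} proves the conclusion of their first question, relative to $\MM$, from large cardinals.
As for the second, it shows that the completeness which $(*)$ gives to $L(\pw(\omega_1))$ extends to $\omega_1$-sequences of arbitrary ordinals, and that $\MM$ already supplies it.

In practice the theorem allows one to prove facts about $\C$ by forcing them.

\begin{corollary}
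Assume $\LC+\MM$, and let $\varphi$ be a sentence.
If some poset forces $\MM$ together with $\C\models\varphi$, then $\C\models\varphi$.
\end{corollary}

In particular, whatever can be verified about $\C$ in the model of \cite{FMS}, using the details of the iteration, is true under $\LC+\MM$.
One cannot replace $\MM$ by $\mathsf{MM}$ here.
Larson \cite{La08} forced $\mathsf{MM}$ together with a wellordering of the reals which is definable over $H(\omega_2)$ without parameters, and $(*)$ implies that there is no such wellordering.

The proof rests on a recent method of Poveda \cite{Po}.
To derive Tower Sealing from a supercompact cardinal, he forces with small elementary substructures, ordered by end extension.
He shows that the resulting extension of $V$ is, up to a large rank, a stationary tower extension of the transitive collapse of the generic substructure.
We add two ideas to this.

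The first is to apply $\MM$ to Poveda's poset.
As is well known, $\MM$ lets a stationary tower absorb any small stationary set preserving forcing.
To compare two models of $\MM$, one would like their towers to absorb pieces of one another in turn, as in Woodin's proof for $L(\Ord^\omega)$.
Each absorption must then take place over the part of the generic filter which has already been chosen.
This calls for substructures $X$ which carry a generic filter extending the filter that $X$ itself induces on the tower.
Applying $\MM$ to the tower gives no control over which filter one gets.
Applying it to Poveda's poset does.

The second idea starts the comparison when the two models disagree about $\omega_1$.
We force with the product of their countable stationary towers, and show that both generic ultrapowers are correct about stationary sets in the product extension.

\subsection{Problems}
This paper does not settle the two largest problems discussed in \cite{BLS}, namely the HOD conjecture and the existence of Woodin cardinals in forcing extensions of Nairian models.
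Moreover, our argument uses supercompactness in an essential way, so the following form of their question remains.

\begin{question}
Does Theorem \ref{main} follow from a proper class of Woodin limits of Woodin cardinals, or from the absoluteness of the theory of $\mathrm{CM}^+$?
\end{question}

Our comparison makes two models agree about $\omega_1$-sequences, but we do not know that they agree about clubs of countable sets.

\begin{question}
Does Theorem \ref{main} hold when $\C$ is built relative to the club filters on the sets $\pw_{\omega_1}(\lambda)$?
\end{question}

\subsection{Reader's guide}
Section \ref{towers} fixes terminology and lists the standard facts we use. The rest of the paper is arranged as follows.
\vspace{1em}

\noindent
(1) Part 1 makes no use of forcing axioms.
It presents Poveda's method in the form we need (Theorem \ref{hullthm}), which includes substructures of size $\omega_1$ that need not contain $\omega_1$.
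Since that case is not covered by the statement of \cite[Theorem 2.1]{Po}, we give complete proofs.
\vspace{1em}

\noindent
(2) Part 2 begins with the absorption theorem (Theorem \ref{absorb}) and derives from it a comparison process for models of $\MM$ (Theorem \ref{compare}).
\vspace{1em}

\noindent
(3) Section \ref{products} treats products of countable towers, and is needed only for clause (1) of Theorem \ref{main}.
Section \ref{final} completes the proof.

\section{Stationary towers}\label{towers}

Throughout the paper $\mu$ is either $\omega_1$ or $\omega_2$, and $\pw_\mu(z)$ is the set of subsets of $z$ of size less than $\mu$.
For nonempty $z$, a set $a\subseteq\pw_\mu(z)$ is \textbf{stationary} if every $F\colon z^{<\omega}\to z$ has a closure point in $a$.
In this case $z=\bigcup a$.

\begin{definition}
Let $\kappa$ be inaccessible.
\begin{enumerate}
\item A set $X$ \textbf{captures} $a$ if $X\cap\bigcup a\in a$.
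\item The tower $\T^\mu_\kappa$ consists of the $a\in V_\kappa$ which are stationary in $\pw_\mu(\bigcup a)$.
We set $b\leq a$ if $\bigcup a\subseteq\bigcup b$ and every member of $b$ captures $a$.
\item When the tower $\T$ is understood, $G_X$ is the set of $a\in X\cap\T$ which $X$ captures.
We say that $X$ is \textbf{self-generic} if $G_X$ meets every dense subset of $\T$ which belongs to $X$.
\end{enumerate}
\end{definition}

Thus $\T^{\omega_1}_\kappa$ is Woodin's countable tower $\mathbb{Q}_{<\kappa}$, and it is a subset of $\T^{\omega_2}_\kappa$.
We do not require members of conditions in $\T^{\omega_2}_\kappa$ to contain $\omega_1$, so this tower may collapse $\omega_1$.
The following facts are proved as for the usual towers (see \cite[Chapter 2]{La04}).
\begin{enumerate}
\item[(T1)] If $a\in\T^\mu_\kappa$ and $\bigcup a\subseteq z$, then stationarily many $X\in\pw_\mu(z)$ capture $a$.
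\item[(T2)] A choice function on a stationary set is constant on a stationary subset.
\item[(T3)] A generic $G\subseteq\T^\mu_\kappa$ gives an elementary $j\colon V\to\Ult(V,G)$.
The ultrapower is formed from the functions $f\in V$ with domain $\pw_\mu(z)$ for some $z\in V_\kappa$.
Such an $f$ represents $j(f)(j[z])$, and $a\in G$ if and only if $j[\bigcup a]\in j(a)$.
\end{enumerate}

\begin{definition}
Let $M\subseteq W$ be transitive models.
Then $M$ is \textbf{correct} in $W$ if $\omega_1^M=\omega_1^W$ and every stationary subset of $\omega_1$ of $M$ is stationary in $W$.
\end{definition}

We use $\MM$ through the following standard equivalent (see \cite{Wo10,Vi16a}).

\begin{fact}\label{mm}
Assume $\MM$. Let $\mathbb{P}$ be stationary set preserving, let $\chi$ be a large regular cardinal, and let $x\in H(\chi)$.
Then there are a transitive $P$ of size $\omega_1$, an elementary $\tau\colon P\to H(\chi)$ with $x$ and $\mathbb{P}$ in its range,
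and a $P$-generic filter $K\subseteq\tau^{-1}(\mathbb{P})$ in $V$ such that $P[K]$ is correct in $V$.
\end{fact}

Since $\omega_1^P=\omega_1$, the map $\tau$ is the identity on $\omega_1+1$.
Hence $\tau(y)=\tau[y]$ whenever $y$ has size at most $\omega_1$ in $P$.

Filters generic over $V$ are taken in an outer universe in which the relevant families of dense sets are countable.

\begin{lemma}\label{quotient}
Let $\mathbb{A}$ and $\mathbb{B}$ be posets and let $p\in\mathbb{A}$.
Suppose that $b\in\mathbb{B}$ forces that $\dot F$ is a $V$-generic filter on $\mathbb{A}$ containing $p$.
Then there is $r\leq p$ such that every $V$-generic filter on $\mathbb{A}$ containing $r$ is $\dot F_G$ for some $V$-generic $G\subseteq\mathbb{B}$ containing $b$.
\end{lemma}

\begin{proof}
Pass to the Boolean completions.
The map $e(s)=\|s\in\dot F\|\wedge b$ is a complete homomorphism with $e(p)=b$, and its kernel is a principal ideal.
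Take $r\leq p$ disjoint from the generator of the kernel.
Then $e$ is a complete embedding below $r$, and $G$ is obtained by forcing with the quotient.
\end{proof}

\part{Forcing a self-generic hull}

For the rest of the paper we assume that there is a proper class of Woodin cardinals.
The poset studied in this part and the strategy for analyzing it are due to Poveda \cite{Po}.

\section{Hulls}

Fix $\mu$ and a cardinal $\kappa$ which is $2^\kappa$-supercompact, and let $\T=\T^\mu_\kappa$.

\begin{definition}
A \textbf{frame} is an increasing sequence $\vec\rho=\langle\rho_n:n<\omega\rangle$ of inaccessible cardinals above $\kappa$. Let $\lambda$ be its supremum.
\begin{enumerate}
\item A \textbf{hull} for $\vec\rho$ is a set $X\in\pw_\mu(V_\lambda)$ such that $\kappa\in X$ and, for all $n$, $V_{\rho_n}\in X$ and $X\cap V_{\rho_n}\prec V_{\rho_n}$.
\item For an ordinal $\nu$, let $\nu_X=\sup(X\cap\nu)$.
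\item $\X(\vec\rho)$ is the set of hulls, where $Y\leq X$ if $X\subseteq Y$ and $Y\cap V_{\kappa_X}=X\cap V_{\kappa_X}$.
\item For a hull $X$ and $Z\in\pw_\mu(V_\lambda)$, let
\[X[Z]=\{f(s): f\in X\text{ is a function and }s\in Z^{<\omega}\cap\mathrm{dom}(f)\}.\]
\end{enumerate}
\end{definition}

The set $X[Z]$ is a hull containing $X\cup Z$.
This follows from the Tarski--Vaught criterion, as $X$ contains Skolem functions for each $V_{\rho_n}$ and is closed under composition.
The union of a directed set of fewer than $\mu$ conditions in $\X(\vec\rho)$ is a lower bound for it.
So $\X(\vec\rho)$ adds no sequences of ordinals of length less than $\mu$.

If $Y\leq X$ and $z\in X\cap V_\kappa$, then $Y\cap z=X\cap z$. In particular $G_X\subseteq G_Y$.

\begin{lemma}\label{onestep}
Let $X$ be a hull, let $\nu\in X$ be inaccessible, and let $\cU\in X$ be a $\nu$-complete ultrafilter.
If $y\in\bigcap(\cU\cap X)$, then $X[\{y\}]\cap V_{\nu_X}=X\cap V_{\nu_X}$.
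\end{lemma}

\begin{proof}
Suppose that $f\in X$, $\gamma\in X\cap\nu$ and $f(y)\in V_\gamma$.
The set of points which $f$ maps into $V_\gamma$ is in $X$ and contains $y$, so it is $\cU$-large.
As $|V_\gamma|<\nu$, $f$ is constant on some $B\in\cU\cap X$.
The constant value is in $X$, and it equals $f(y)$ because $y\in B$.
\end{proof}

Note that $\bigcap(\cU\cap X)\in\cU$.
Using a normal measure on $\kappa$, we see that every hull has extensions $Y$ with $\kappa_Y$ arbitrarily large below $\kappa$.

The next lemma goes back to \cite{FMS} and to Woodin's analysis of the stationary tower.

\begin{lemma}\label{capture}
If $X$ is a hull and $D\in X$ is dense in $\T$, then there is $Y\leq X$ such that $G_Y$ meets $D$.
\end{lemma}

\begin{proof}
Let $b$ be the set of $Z\prec V_{\kappa+1}$ of size less than $\mu$ for which there is no $Z'\prec V_{\kappa+1}$ of size less than $\mu$ such that
\[Z\subseteq Z',\qquad Z'\cap V_{\kappa_Z}=Z\cap V_{\kappa_Z},\qquad G_{Z'}\cap D\neq\emptyset.\]

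\begin{claim} $b$ is not stationary in $\pw_\mu(V_{\kappa+1})$.
\end{claim}
\begin{proof}
Suppose it is, and let $i\colon V\to N$ witness that $\kappa$ is $2^\kappa$-supercompact.
Then $b\in i(\T)$, so there is $c\in i(D)$ with $c\leq b$.
In $N$, let $Y$ be an elementary substructure of a large rank initial segment which has size less than $\mu$, contains $c$, $i(V_{\kappa+1})$ and $i\rest V_{\kappa+1}$, and captures $c$.
Then $Z=Y\cap V_{\kappa+1}$ is in $b$.

Let $Z'=Y\cap i(V_{\kappa+1})$.
We have $i(Z)=i[Z]\subseteq Z'\prec i(V_{\kappa+1})$ and $\sup(i(Z)\cap i(\kappa))=\kappa_Z<\kappa$.
Both $Z'$ and $i(Z)$ meet $V_{\kappa_Z}$ in $Z\cap V_{\kappa_Z}$.
Finally, $Z'$ contains and captures $c$.
So $i(Z)\notin i(b)$, a contradiction.
\end{proof}

A function witnessing the claim belongs to $X$, so $Z=X\cap V_{\kappa+1}$ is not in $b$.
Let $Z'$ witness this, and let $Y=X[Z'\cap V_\kappa]$.
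Suppose that $f\in X$, $s\in(Z'\cap V_\kappa)^{<\omega}$ and $f(s)\in V_\kappa$.
Then $f\cap V_\kappa\in Z\subseteq Z'$, so $f(s)\in Z'$.
Hence $Y\cap V_\kappa=Z'\cap V_\kappa$, and $Y$ is as required.
\end{proof}

Applying Lemma \ref{capture} repeatedly, and taking unions at limits, we find below any hull a self-generic one.
Let $s_\kappa$ be the set of self-generic $Z\prec V_{\kappa+1}$ of size less than $\mu$.

\begin{corollary}\label{skappa}
Let $\delta>\kappa$ be inaccessible.
\begin{enumerate}
\item $s_\kappa$ is a condition in $\T^\mu_\delta$ which is compatible with every $a\in\T$.
\item $s_\kappa$ forces that $\dot G\cap V_\kappa$ is $V$-generic for $\T$.
\item Every $b\leq s_\kappa$ has a \textbf{reduction} to $\T$, that is, a condition $c\in\T$ all of whose extensions in $\T$ are compatible with $b$.
\end{enumerate}
\end{corollary}

\begin{proof}
For (1), given $F\colon V_{\kappa+1}^{<\omega}\to V_{\kappa+1}$, take a hull $X$ which contains $F$ and $a$ and captures $a$.
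If $Y\leq X$ is self-generic, then $Y\cap V_{\kappa+1}$ is in $s_\kappa$, captures $a$, and is closed under $F$.

For (2), let $D\subseteq\T$ be dense and let $b\leq s_\kappa$.
We may assume that every member of $b$ contains $D$.
By (T2), there are $a\in D$ and a stationary $b'\subseteq b$ all of whose members capture $a$. So $b'\leq a$.

If (3) failed for $b$, then the conditions in $\T$ incompatible with $b$ would be dense, contradicting (2).
\end{proof}

The last lemma of this section allows any given set to be read off from a hull.
Its first step is Poveda's covering lemma \cite[Lemma 2.12]{Po}.
The second uses Solovay's device of coding an ordinal by a member of a stationary partition.

\begin{lemma}\label{coding}
Suppose that $\kappa$ is supercompact, $X$ is a hull, and $x\in V_{\rho_n}$.
Then there are $Y\leq X$, $\nu\in Y\cap\kappa$, and a function $f\in Y\cap V_{\rho_n}$ with domain $\pw_\mu(\nu)$ such that $f(Y\cap\nu)=x$.
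\end{lemma}

\begin{proof}
Let $\cU\in X$ be a fine $\kappa$-complete ultrafilter on $\pw_\kappa(V_{\rho_n})$.
Choose $y\in\bigcap(\cU\cap X)$ with $\kappa_X\cup\{x\}\subseteq y$, and let $Y_0=X[\{y\}]$.
By Lemma \ref{onestep}, $Y_0\leq X$.
Let $\gamma=|y|^+$, so that $\gamma\in Y_0$ and $\kappa_X<\gamma<\kappa$.
In $Y_0$ we can find
\begin{itemize}
\item a surjection $e\colon\gamma\to y$,
\item a measurable cardinal $\nu\in(\gamma,\kappa)$ and a normal measure $\cU'$ on $\nu$, and
\item a partition $\langle S_\xi:\xi<\gamma\rangle$ of $\{\sigma<\nu:\mathrm{cf}(\sigma)=\omega\}$ into stationary sets.
\end{itemize}
Define $f$ on $\pw_\mu(\nu)$ by letting $f(Z)=e(\xi)$ if $\sup Z\in S_\xi$, and $f(Z)=e(0)$ if there is no such $\xi$.
Then $f\in Y_0\cap V_{\rho_n}$.

Fix $\xi$ with $e(\xi)=x$.
Let $N$ be an elementary substructure of a large $H(\chi)$ such that $Y_0,\cU'\in N$ and $N\cap\nu$ is an ordinal $\sigma\in S_\xi$.
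Let $\langle\sigma_m:m<\omega\rangle$ be cofinal in $\sigma$.
Given $Y_m\in N$, choose $\beta_m\in N\cap\bigcap(\cU'\cap Y_m)$ above $\sigma_m$, and let $Y_{m+1}=Y_m[\{\beta_m\}]$, which is again in $N$.

Let $Y=\bigcup_m Y_m$.
By Lemma \ref{onestep}, $Y\cap V_\gamma=Y_0\cap V_\gamma$, so $Y\leq X$.
Each $Y_m\cap\nu$ is bounded in $\sigma$, since $Y_m\in N$, while the $\beta_m$ are cofinal in $\sigma$.
Therefore $\sup(Y\cap\nu)=\sigma$ and $f(Y\cap\nu)=x$.
\end{proof}

\section{The generic hull}

In this section $\kappa$ is supercompact. The notation $V_\rho$, with no superscript, always refers to the ground model.

\begin{notation}
Let $H\subseteq\X(\vec\rho)$ be $V$-generic.
For $n<\omega$, let $\cX_n=V_{\rho_n}\cap\bigcup H$, an elementary substructure of $V_{\rho_n}$.
Let $\pi_n\colon Q_n\to V_{\rho_n}$ be the inverse of its transitive collapse.
Let $\bar\kappa=\pi_n^{-1}(\kappa)$ and $G^H=\pi_n^{-1}[G_{\cX_n}]$. Neither depends on $n$.
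\end{notation}

\begin{lemma}\label{generichull}
For every $n$, the following hold.
\begin{enumerate}
\item $G^H$ is a $Q_n$-generic filter on $\pi_n^{-1}(\T)$.
\item $\Ult(Q_n,G^H)$ is isomorphic to $V_{\rho_n}$, and under this isomorphism the ultrapower map is $\pi_n$.
\item $\bar\kappa=\mu$.
\item $H$ is the set of hulls $X$ such that $V_{\kappa_X}\cap\bigcup H\subseteq X\subseteq\bigcup H$.
\end{enumerate}
\end{lemma}

\begin{proof}
We drop the subscript $n$.
If $z\in\cX\cap V_\kappa$, then $\cX\cap z=X\cap z$ for any $X\in H$ containing $z$, so $\cX\cap z\in V$.
This set is closed under every $F\colon z^{<\omega}\to z$ in $\cX$. By elementarity,
\begin{equation}\tag{$*$}
\text{if $B\in\cX$ and $\cX\cap z\in B\subseteq\pw_\mu(z)$, then $B$ is stationary and $B\in G_\cX$.}
\end{equation}

(1) Clearly $G_\cX$ is closed upwards in $\cX\cap\T$.
Given $a,b\in G_\cX$, apply $(*)$ to the set of $Z\in\pw_\mu(\bigcup a\cup\bigcup b)$ which capture both.
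This gives a common extension in $G_\cX$.
By Lemma \ref{capture} and the genericity of $H$, $\cX$ is self-generic.

(2) Send the class of a function $f\in Q$, where $\pi(f)$ has domain $\pw_\mu(z)$, to $\pi(f)(\cX\cap z)$.
By $(*)$ and the definition of $G^H$, this is a well defined map which preserves $=$, $\in$ and their negations.
It sends the class of the constant function with value $u$ to $\pi(u)$.
By Lemma \ref{coding} and the genericity of $H$, it is onto $V_{\rho_n}$.

(3) The set $\cX\cap\kappa$ is unbounded in $\kappa$, and its proper initial segments have size less than $\mu$.
In $V[H]$ the cofinality of $\kappa$ is at least $\mu$. So the order type is $\mu$.

(4) Members of $H$ have the stated property.
Conversely, let $X$ have it.
For each $x\in X$, the set of hulls which either contain $x$ or have no extension containing $x$ is dense and open.
As $|X|<\mu$, some $X'\in H$ lies in all of these sets.
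Then $X\subseteq X'\subseteq\bigcup H$, so $X'\leq X$ and $X\in H$.
\end{proof}

The following theorem is our version of the equality $(\Upsilon)$ of \cite{Po}.

\begin{theorem}\label{hullthm}
Let $\rho>\kappa$ be inaccessible, $a\in\T$ and $x\in V_{\rho+\omega}$.
There are a frame $\vec\rho$ with $\rho_0=\rho$ and a hull $X_0$ for $\vec\rho$, containing $a$ and $x$ and capturing $a$,
such that for every $V$-generic $H\subseteq\X(\vec\rho)$ with $X_0\in H$,
\[Q_0[G^H]=V_\rho^{V[H]}.\]
\end{theorem}

\begin{proof}
Let $\vec\rho$ be any frame with $\rho_0=\rho$, let $\lambda$ be its supremum, and let $\vec\theta$ be a frame with $\theta_0>\lambda$.
Let $X_0'$ be a hull for $\vec\theta$ which contains $\vec\rho$, $a$ and $x$ and captures $a$.
Set $X_0=X_0'\cap V_\lambda$.

\begin{claim} The map $X'\mapsto X'\cap V_\lambda$ is a projection from $\X(\vec\theta)$ below $X_0'$ to $\X(\vec\rho)$ below $X_0$.
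\end{claim}
\begin{proof}
The map is order preserving. Let $X'\leq X_0'$ and $Y\leq X'\cap V_\lambda$.
Suppose that $f\in X'$, $s\in Y^{<\omega}$ and $f(s)\in V_\lambda$.
Choose $n$ with $s,f(s)\in V_{\rho_n}$.
Then $f\cap V_{\rho_n}\in X'\cap V_\lambda\subseteq Y$, so $f(s)\in Y$.
Hence $X'[Y]\cap V_\lambda=Y$, and it follows that $X'[Y]\leq X'$.
\end{proof}

Given $H$, we may therefore pass to a further extension and fix a $V$-generic $H'\subseteq\X(\vec\theta)$ which contains $X'_0$ and projects to $H$.
So $\bigcup H=V_\lambda\cap\bigcup H'$.
Let $\pi'_n\colon Q'_n\to V_{\theta_n}$ be the maps associated to $H'$.
Then $G^{H'}=G^H$; call this filter $G$.
Also $Q_0$ is the rank initial segment of $Q_1'$ at $\bar\rho=(\pi'_1)^{-1}(\rho)$, which is inaccessible in $Q_1'$ and above $\bar\kappa$.
Hence $Q_0[G]$ is the rank initial segment of $Q_1'[G]$ at $\bar\rho$.

The model $Q'_1[G]$ satisfies $\mathsf{ZFC}$, so it contains the transitive collapse of $\Ult(Q_0',G)$ and the ultrapower map.
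By Lemma \ref{generichull}(2), these are $V_{\theta_0}$ and $\pi'_0$.
Thus $Q_1'[G]$ contains $\X(\vec\rho)$ and $\bigcup H=V_\lambda\cap\mathrm{rge}(\pi_0')$.
By Lemma \ref{generichull}(4) it contains $H$, and so
\[V_{\theta_0}^{V[H]}=V_{\theta_0}[H]\subseteq Q_1'[G].\]
Therefore every set in $V[H]$ of rank less than $\bar\rho$ is in $Q_0[G]$.
Conversely $Q_0[G]\subseteq V[H]$, since $Q_0$ and $G$ are in $V[H]$.

Finally, $\bar\rho$ is inaccessible in $Q_1'[G]$, so $\Ult(Q_0,G)$ has height $\bar\rho$.
By Lemma \ref{generichull}(2), $\bar\rho=\rho$.
\end{proof}

\section{The generic ultrapower}

We now read off the properties of the generic ultrapower that Part 2 requires.
For the usual towers, clause (1) below is due to Woodin (see \cite{La04}), and clause (3) is Poveda's Tower Sealing theorem.

\begin{theorem}\label{ultrapower}
Let $\kappa$ be supercompact, let $G\subseteq\T^\mu_\kappa$ be $V$-generic, and let $j\colon V\to M$ be the generic ultrapower.
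\begin{enumerate}
\item $M$ is wellfounded and $j(\mu)=\kappa$. In $V[G]$, $\kappa$ is regular and $M^{<\kappa}\subseteq M$.
\item Every sequence of ordinals in $V[G]$ of length less than $\kappa$ can be computed from a member of $V$ and $G\cap V_\alpha$, for some $\alpha<\kappa$.
\item $(\uB)^M=(\uB)^{V[G]}$.
\end{enumerate}
\end{theorem}

\begin{proof}
Let $\rho>\kappa$ be inaccessible, and consider the situation of Theorem \ref{hullthm}.
The generic ultrapower of $Q_0$ is $V_\rho$, the extension $Q_0[G^H]$ is $V_\rho^{V[H]}$, and $\bar\kappa=\mu=\pi_0(\mu^{Q_0})$.
Since $H$ adds no sequences of length less than $\mu$, clause (1) holds for $Q_0$ and $G^H$.

Next, a set which is universally Baire in $V_\rho$ is universally Baire in $V$, because $V_\kappa\prec_{\Sigma_2}V$.
It remains so in $V[H]$, which has the same reals, and hence in $V_\rho^{V[H]}$.
So the inclusion $\subseteq$ of clause (3) holds for $Q_0$ and $G^H$.

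If some $a\in\T^\mu_\kappa$ forced over $V_\rho$ that one of these statements fails, we could apply Theorem \ref{hullthm} to $a$.
Then $\pi_0^{-1}(a)\in G^H$ would force the same over $Q_0$, a contradiction.
So both statements hold for $V_\rho$ and $G$.
As $\rho$ was arbitrary, they hold for $V$ and $G$.

For (2), fix a name for the sequence.
Each entry is decided by a condition in $G$, and since $\kappa$ is regular in $V[G]$, these conditions can be found in a single $V_\alpha$.

It remains to prove the inclusion $\supseteq$ of (3).
We recall the following facts, for which see \cite{St09}.
A tower of measures $\langle\cU_n:n<\omega\rangle$ is \emph{countably complete} if, whenever $B_n\in\cU_n$ for all $n$, there is $u$ with $u\rest n\in B_n$ for all $n$.
It fails to be so exactly when there are ordinal valued functions $f_n$ such that $f_{n+1}(t)<f_n(t\rest n)$ for $\cU_{n+1}$-almost all $t$.
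A homogeneity system $\langle\cU_s:s\in\omega^{<\omega}\rangle$ of measures on finite sequences of ordinals \emph{determines} the set of reals $x$ for which $\langle\cU_{x\rest n}:n<\omega\rangle$ is countably complete.
By theorems of Martin, Steel and Woodin, a proper class of Woodin cardinals implies that $A\in\uB$ if and only if, for every $\eta$, $A$ is determined by a system of $\eta$-complete measures.

Let $A\in(\uB)^{V[G]}$ and $\eta>2^\kappa$, and fix such a system in $V[G]$.
By the L\'evy--Solovay theorem its measures are generated by measures $\cU_s\in V$, and ordinal valued functions agree almost everywhere with functions in $V$.
By (1), the system $\langle j(\cU_s):s\in\omega^{<\omega}\rangle$ is in $M$.
We check that it determines $A$ there.

If $x\notin A$, as witnessed by functions $f_n\in V$, then the functions $j(f_n)$ show that the corresponding tower in $M$ is not countably complete.
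Suppose $x\in A$ and $B'_n\in j(\cU_{x\rest n})$ for all $n$.
As $B_n'$ is represented by a function with fewer than $\kappa$ values, it contains $j(B_n)$ for some $B_n\in\cU_{x\rest n}$.
If $u\rest n\in B_n$ for all $n$, then $j\circ u\in M$ and $(j\circ u)\rest n\in B_n'$ for all $n$.
Since $\eta$ was arbitrary, $A\in(\uB)^M$.
\end{proof}

\begin{lemma}\label{sameub}
Two set generic extensions of $V$ with the same countable sequences of ordinals have the same universally Baire sets.
\end{lemma}

\begin{proof}
They have the same reals and the same countable sequences of elements of $V$.
For large $\eta$, the $\eta$-complete measures of either model are those generated by $\eta$-complete measures of $V$.
So the two models have the same systems of such measures, and they agree about which towers are countably complete.
\end{proof}

\part{Comparing models of $\MM$}

\section{Absorption over a given generic}

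The main point of the next theorem is clause (b).
The generic filter for the tower is the one which $X$ itself induces.

\begin{theorem}\label{absorb}
Assume $\MM$. Let $\kappa$ be supercompact, let $\T=\T^\mu_\kappa$, and let $\dot{\mathbb{K}}$ be a $\T$-name for a poset.
Suppose that $p=(a,\dot q)\in\T*\dot{\mathbb{K}}$ forces that the generic ultrapower of $V$ is correct in the extension by $\T*\dot{\mathbb{K}}$.
Let $\rho>\kappa$ be inaccessible with $p,\dot{\mathbb{K}}\in V_\rho$.

Then there are stationarily many $X\in\pw_{\omega_2}(V_\rho)$ such that $\kappa,p,\dot{\mathbb{K}}\in X\prec V_\rho$ and,
letting $\pi_X\colon\bar X\to X$ invert the transitive collapse, there is a filter $G*K$ with the following properties.
\begin{enumerate}
\item[(a)] $G*K$ is $\bar X$-generic for $\pi_X^{-1}(\T*\dot{\mathbb{K}})$ and contains $\pi_X^{-1}(p)$.
\item[(b)] $G=\pi_X^{-1}[G_X]$.
\item[(c)] $\bar X[G*K]$ is correct in $V$.
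\end{enumerate}
\end{theorem}

\begin{proof}
Fix $F\colon V_\rho^{<\omega}\to V_\rho$.
Apply Theorem \ref{hullthm} to $a$ and $x=(F,p,\dot{\mathbb{K}})$, obtaining $\vec\rho$ and $X_0$.
Suppose that $H\subseteq\X(\vec\rho)$ is $V$-generic with $X_0\in H$.
Then $\pi_0^{-1}(a)\in G^H$.
Let $\mathbb{K}^H$ be the poset $\pi_0^{-1}(\dot{\mathbb{K}})_{G^H}$ restricted below the condition $\pi_0^{-1}(\dot q)_{G^H}$.
Let $\mathbb{Y}$ be the two-step iteration which first adds such an $H$ and then forces with $\mathbb{K}^H$.

\begin{claim}\label{ssp}
$\mathbb{Y}$ is stationary set preserving. If $H*K\subseteq\mathbb{Y}$ is $V$-generic, then $Q_0[G^H][K]=V_\rho^{V[H*K]}$.
\end{claim}
\begin{proof}
The equality follows from Theorem \ref{hullthm}, since $\mathbb{K}^H\in Q_0[G^H]=V_\rho^{V[H]}$.
By the assumption on $p$ and the elementarity of $\pi_0$, the model $\Ult(Q_0,G^H)$ is correct in $Q_0[G^H][K]$.
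By Lemma \ref{generichull}, this ultrapower is $V_\rho$.
So $V$ is correct in $V[H*K]$.
\end{proof}

Apply Fact \ref{mm} to $\mathbb{Y}$.
We get $\tau\colon P\to H(\chi)$, with all of the objects named above in its range, and a $P$-generic filter $H*K\in V$ such that $P[H*K]$ is correct in $V$.
From now on let $\cX_0$, $Q_0$ and $G^H$ be as computed in $P[H]$, and set
\[X=\tau[\cX_0].\]
Then $|X|\leq\omega_1$ and $\kappa,p,\dot{\mathbb{K}}\in X\prec V_\rho$.
Moreover $X$ is closed under $F$, because $\cX_0$ is closed under $\tau^{-1}(F)$.
The transitive collapse of $X$ is $Q_0$, so $G^H*K$ satisfies (a).
By Claim \ref{ssp} applied in $P$, the models $Q_0[G^H][K]$ and $P[H*K]$ have the same subsets of $\omega_1$. This gives (c).

For (b), let $c\in\cX_0\cap\tau^{-1}(\T)$, and choose a hull $Y\in H$ with $c\in Y$.
Then $y=\cX_0\cap\bigcup c$ equals $Y\cap\bigcup c$.
So $y$ is an element of $P$, and has size at most $\omega_1$ there. Hence
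\[\tau(y)=\tau[y]=X\cap\textstyle\bigcup\tau(c).\]
Now $y\in c$ if and only if $\tau(y)\in\tau(c)$.
That is, $\cX_0$ captures $c$ if and only if $X$ captures $\tau(c)$.
Therefore $G^H=\pi_X^{-1}[G_X]$.
\end{proof}

\begin{definition}
A \textbf{stage} over $V$ below $\delta$ is either the empty set or a $V$-generic filter $g\subseteq\T^\mu_\kappa$, where $\mu\in\{\omega_1,\omega_2\}$ and $\kappa<\delta$ is supercompact.
For the empty stage we put $V[g]=\Ult(V,g)=V$.
\end{definition}

\begin{corollary}\label{extend}
Assume $\MM$, and let $\delta$ be a supercompact limit of supercompact cardinals. Suppose that
\begin{itemize}
\item $g$ is a stage over $V$ below $\delta$,
\item $W$ is a generic extension of $V[g]$ by a poset of size less than $\delta$, and
\item $\Ult(V,g)$ is correct in $W$.
\end{itemize}
Let $D\in V$ be dense in $\T^{\omega_2}_\delta$ and let $\beta<\delta$.
Then there are a supercompact $\alpha\in(\beta,\delta)$ and a $V$-generic $h\subseteq\T^{\omega_2}_\alpha$
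such that $g\subseteq h$, $h$ meets $D$, $W\subseteq V[h]$, and $W$ is correct in $V[h]$.
\end{corollary}

\begin{proof}
Suppose first that $g$ is generic for $\T=\T^\mu_\kappa$.
Write $W=V[g*k]$, where $g*k$ is generic for $\mathbb{A}=\T*\dot{\mathbb{K}}\in V_\rho$ and $\rho<\delta$ is inaccessible.
Fix $p_0\in g*k$ forcing that the generic ultrapower is correct in the extension by $\mathbb{A}$.

Let $p\leq p_0$, and let $b\in\T^{\omega_2}_\delta$ be the stationary set given by Theorem \ref{absorb}.
Suppose that $G\subseteq\T^{\omega_2}_\delta$ is $V$-generic with $b\in G$, and let $j\colon V\to M$ be the generic ultrapower.
Then $j[V_\rho]\in j(b)$.
The transitive collapse of $j[V_\rho]$ is $V_\rho$.
By (T3), for $c\in\T$, the set $j[V_\rho]$ captures $j(c)$ if and only if $c\in G$.
So $M$ contains a $V$-generic filter $F\subseteq\mathbb{A}$ such that
\begin{enumerate}
\item $p\in F$,
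\item the first coordinate of $F$ is $G\cap\T$, and
\item $V_\rho[F]$ is correct in $M$.
\end{enumerate}
By Theorem \ref{ultrapower}(1), $M$ and $V[G]$ have the same $\omega_1$ and the same subsets of it. So $V[F]$ is correct in $V[G]$.

Let $\dot F$ name such a filter, and apply Lemma \ref{quotient}.
The resulting conditions $r$ are dense below $p_0$, so one of them is in $g*k$.
Hence there is a $V$-generic $G\subseteq\T^{\omega_2}_\delta$ such that $g\subseteq G$, $W\subseteq V[G]$, and $W$ is correct in $V[G]$.
If $g$ is empty we obtain such a $G$ in the same way, using Fact \ref{mm} in place of Theorem \ref{absorb}.

By Corollary \ref{skappa}(1) and genericity, $s_\alpha\in G$ for cofinally many supercompact $\alpha<\delta$.
For these $\alpha$, the filter $h=G\cap V_\alpha$ is $V$-generic for $\T^{\omega_2}_\alpha$.
If $\alpha$ is large enough, then $h$ contains $g$ and meets $D$, and by Theorem \ref{ultrapower}(2), $W\subseteq V[h]$.
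Since $V[h]\subseteq V[G]$, $W$ is correct in $V[h]$.
\end{proof}

\section{The comparison}

\begin{theorem}\label{compare}
Let $\delta$ be a supercompact limit of supercompact cardinals, and let $U_0$, $U_1$ and $W$ be generic extensions of $V$ by posets in $V_\delta$.
Suppose that for each $i<2$,
\begin{itemize}
\item $U_i\models\MM$,
\item $g_i$ is a stage over $U_i$ below $\delta$ with $U_i[g_i]\subseteq W$, and
\item $\Ult(U_i,g_i)$ is correct in $W$.
\end{itemize}
Then there are $U_i$-generic filters $G_i\subseteq(\T^{\omega_2}_\delta)^{U_i}$
such that $U_0[G_0]$ and $U_1[G_1]$ have the same $\omega_1$ as $W$, and the same $\omega_1$-sequences of ordinals as each other.
\end{theorem}

\begin{proof}
In each $U_i$, $\delta$ is still a supercompact limit of supercompact cardinals.
In the outer universe, list the dense subsets of $(\T^{\omega_2}_\delta)^{U_i}$ which lie in $U_i$ as $\langle D_{2m+i}:m<\omega\rangle$, and list $\delta$ as $\langle\beta_n:n<\omega\rangle$.
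Write $U_n$ for $U_i$ when $n\equiv i\pmod 2$.

We construct stages $h_n$ over $U_n$ below $\delta$, and models $W_1\subseteq W_2\subseteq\cdots$, each a generic extension of $V$ by a poset in $V_\delta$.
We maintain the following for all $n$:
\begin{equation}\tag{$*_n$}
U_n[h_n]\subseteq W_{n+1}\text{, and $\Ult(U_n,h_n)$ is correct in $W_{n+1}$.}
\end{equation}
Begin with $h_0=g_0$, $h_1=g_1$ and $W_1=W$, so that $(*_0)$ holds.

Suppose that $(*_n)$ holds.
By the intermediate model theorem \cite[Lemma 15.43]{Je}, $W_{n+1}$ is a generic extension of $U_n[h_n]$ by a poset of size less than $\delta$.
Apply Corollary \ref{extend} over $U_n$ to $h_n$, $W_{n+1}$, $D_n$ and $\max_{m\leq n}\beta_m$.
This gives a supercompact $\alpha_{n+2}$ and a $U_n$-generic $h_{n+2}\subseteq(\T^{\omega_2}_{\alpha_{n+2}})^{U_n}$ which extends $h_n$ and meets $D_n$.
Let
\[W_{n+2}=U_n[h_{n+2}].\]
Then $W_{n+1}$ is contained in $W_{n+2}$ and is correct in it.

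To verify $(*_{n+1})$, it is now enough to see that $U_{n+1}[h_{n+1}]\subseteq W_{n+1}$ and that $\Ult(U_{n+1},h_{n+1})$ is correct in $W_{n+1}$.
For $n=0$ this is a hypothesis.
For $n\geq1$ we have $W_{n+1}=U_{n+1}[h_{n+1}]$.
By Theorem \ref{ultrapower}(1) with $\mu=\omega_2$, this model has the same subsets of $\omega_1$ as the ultrapower.

Let $G_i=\bigcup_m h_{2m+i}$.
This is a filter on $(\T^{\omega_2}_\delta)^{U_i}$ which meets every $D_{2m+i}$, so it is $U_i$-generic.
The ordinals $\alpha_n$ with $n\equiv i\pmod 2$ and $n\geq 2$ are cofinal in $\delta$.
For such $n$ we have $G_i\cap V_{\alpha_n}^{U_i}=h_n$, because a generic filter is maximal.
It follows that every $W_n$ is contained in both $U_0[G_0]$ and $U_1[G_1]$.

By Theorem \ref{ultrapower}(2), every sequence of ordinals of length less than $\delta$ in $U_i[G_i]$ belongs to some $W_n$.
So both models have exactly the sequences of ordinals of length less than $\delta$ which lie in $\bigcup_n W_n$.
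As every $W_n$ has the same $\omega_1$ as $W$, the theorem follows.
\end{proof}

\section{Products of countable towers}\label{products}

When $U_0$ and $U_1$ disagree about $\omega_1$, or about stationarity, the empty stages cannot be used to begin the comparison.
The following lemma supplies stages that can.
Its proof uses strongly generic conditions in the sense of Mitchell \cite{Mi09}.

\begin{lemma}\label{product}
Let $\kappa$ be supercompact and let $K_0\times K_1$ be $V$-generic for a product of two posets in $V_\kappa$.
For $i<2$, let $U_i=V[K_i]$ and $\T_i=(\T^{\omega_1}_\kappa)^{U_i}$.
Let $g_0\times g_1\subseteq\T_0\times\T_1$ be generic over $U=V[K_0\times K_1]$.
Then $\Ult(U_0,g_0)$ and $\Ult(U_1,g_1)$ are correct in $W=U[g_0\times g_1]$.
\end{lemma}

\begin{proof}
By symmetry we need only consider $M=\Ult(U_0,g_0)$.
By Theorem \ref{ultrapower}, $\omega_1^M=\kappa$.
We show that every stationary $S\subseteq\kappa$ of $M$ contains a limit point of every unbounded $C\subseteq\kappa$ in $W$.
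This also shows that $\kappa$ has uncountable cofinality in $W$, so that $\kappa=\omega_1^W$.

The set $S$ is represented by some $f\in U_0$ with domain $\pw_{\omega_1}(z)^{U_0}$.
We may assume that in $U_0$ every value of $f$ is a stationary subset of $\omega_1$.
Let $\dot S$ be the $\T_0$-name for the set which $f$ represents.

Let $E$ be the set of $\alpha<\kappa$ which are $2^\alpha$-supercompact in $V$ and lie above the ranks of the two small posets.
As $\kappa$ is supercompact, $E$ is stationary in $V$, and so in $U$.
Each $\alpha\in E$ is $2^\alpha$-supercompact in $U_i$.
Let $s^i_\alpha$ be the condition $s_\alpha$ as defined in $U_i$ for $\mu=\omega_1$.

\begin{claim}\label{intoS}
Suppose that $\alpha\in E$, and that $z$ and $a\in\T_0$ have rank less than $\alpha$.
Then some common extension of $a$ and $s^0_\alpha$ forces $\alpha\in\dot S$.
\end{claim}
\begin{proof}
Work in $U_0$. Let
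\[b=\{Z\in s^0_\alpha: Z\text{ captures $a$ and }\ot(Z\cap\alpha)\in f(Z\cap z)\}.\]
By (T3), if $b$ is stationary then it is the desired condition, since $\ot(j[\alpha])=\alpha$.

Fix $F\colon V_{\alpha+1}^{<\omega}\to V_{\alpha+1}$.
We use countable hulls, with $\alpha$ in the role of $\kappa$.
Let $X_0$ be a hull which contains $F$, $z$ and $a$ and captures $a$.
By Lemmas \ref{onestep} and \ref{capture}, there is a descending sequence $\langle X_\xi:\xi<\omega_1\rangle$ of hulls, with unions at limits,
such that each $X_{\xi+1}$ is self-generic and $X_{\xi+1}\cap\alpha\neq X_\xi\cap\alpha$.
The hulls at limit stages are self-generic as well.
The function $\xi\mapsto\ot(X_\xi\cap\alpha)$ is strictly increasing and continuous.
So for some $\xi>0$ its value lies in the stationary set $f(X_0\cap z)$.
Since $X_\xi\cap z=X_0\cap z$, the set $X_\xi\cap V_{\alpha+1}$ is in $b$, and it is closed under $F$.
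\end{proof}

Now work in $U$. Let $\mathbb{R}=\T_0\times\T_1$, and let $\mathbb{R}_\alpha$ be the set of its conditions of rank less than $\alpha$.
Suppose that $(a_0,a_1)\in\mathbb{R}$ forces $\dot C$ to be unbounded in $\kappa$.
Since $\kappa$ is inaccessible and $E$ is stationary, there is $\alpha\in E$ above the ranks of $z$, $a_0$ and $a_1$ with the following property.
\begin{quote}
For every $r\in\mathbb{R}_\alpha$ below $(a_0,a_1)$ and every $\beta<\alpha$, there are $r'\leq r$ in $\mathbb{R}_\alpha$ and $\gamma\in(\beta,\alpha)$ such that $r'\Vdash\gamma\in\dot C$.
\end{quote}
Let $b_0$ be given by Claim \ref{intoS} for $a_0$, and let $b_1$ be a common extension of $a_1$ and $s^1_\alpha$.
It suffices to show that $(b_0,b_1)$ forces $\alpha$ to be a limit point of $\dot C$.

Let $(b_0',b_1')\leq(b_0,b_1)$ and $\beta<\alpha$.
By Corollary \ref{skappa}(3) in $U_i$, $b_i'$ has a reduction $c_i$ to $(\T^{\omega_1}_\alpha)^{U_i}$.
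As $c_i$ is compatible with $a_i$, we may assume that $c_i\leq a_i$.
Choose $r'\leq(c_0,c_1)$ in $\mathbb{R}_\alpha$ which forces some $\gamma\in(\beta,\alpha)$ into $\dot C$.
Each coordinate of $r'$ is compatible with the corresponding $b_i'$.
So some extension of $(b_0',b_1')$ forces that $\dot C$ meets $(\beta,\alpha)$.
\end{proof}

\section{Models of $\MM$ agree about $\C$}\label{final}

We now prove Theorem \ref{main}. In each of its clauses we first arrange the hypotheses of Theorem \ref{compare}.

For clause (1), suppose that two extensions satisfying $\MM$ disagree about $\varphi$.
Then there are conditions in two posets which force $\MM$ and decide the statement in opposite ways.
So we may assume that $U_0=V[K_0]$ and $U_1=V[K_1]$ with $K_0$ and $K_1$ mutually generic.
Let $\kappa$ be a supercompact cardinal above both posets, and let $g_0$, $g_1$ and $W$ be as in Lemma \ref{product}.

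For clause (2), let $U_0=V$ and $U_1=W=U$, and let $g_0$ and $g_1$ be empty.

In either case, use $\LC$ to choose a large enough $\delta$, and let $G_0$ and $G_1$ be given by Theorem \ref{compare}.
Let $j_i\colon U_i\to M_i$ be the generic ultrapower by $G_i$.
By Theorems \ref{ultrapower} and \ref{compare} and Lemma \ref{sameub}, the four models
\[M_0,\qquad U_0[G_0],\qquad U_1[G_1],\qquad M_1\]
have the same $\omega_1$, the same $\omega_1$-sequences of ordinals, and the same universally Baire sets. Therefore
\[\C^{M_0}=\C^{M_1}.\]

It remains to check that $j_0$ and $j_1$ agree on the parameters.
Let $T,T'\in V$ be trees which project to $A$ and its complement, and which continue to project to complements in $U_0[G_0]$ and $U_1[G_1]$.
The map $j_i$ embeds $T$ into $j_i(T)$ and $T'$ into $j_i(T')$, and the trees $j_i(T)$ and $j_i(T')$ have disjoint projections.
Hence $j_i(A^{U_i})=p[T]\cap M_i$, and this set does not depend on $i$.

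In clause (2) we also have
\[j_i(\omega_1^V)=\omega_1^{M_i}=\omega_1^W=\omega_1^V.\]
So $j_i$ fixes every subset of $\omega_1$ in $V$, and hence every $x\in H(\omega_2)^V$.

Both clauses now follow from the elementarity of $j_0$ and $j_1$. \qed

\end{document}
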